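# Logarithmic superdiffusivity for a 2D growth process in the anisotropic KPZ class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Borodin–Ferrari dynamics of lozenge tilings, a $(2+1)$-dimensional growth model in the Anisotropic KPZ (AKPZ) class, in its stationary state of arbitrary non-extremal slope. Its height fluctuations were expected to converge, under diffusive scaling, to the stochastic heat equation. We prove that they do not, and we identify the correct time scale. In the frame moving along the characteristics, fluctuations of wavelength $N$ relax in a time $N^2/\sqrt{\log N}$, up to powers of $\log\log N$. Equivalently, the diffusivity grows like $(\log t)^{1/2+o(1)}$. This answers a question of Cannizzaro, Erhard and Toninelli, who found this behavior for the continuum AKPZ equation. The main ingredients are a sharp mixing expansion for the dimer Gibbs measures and a second-order Boltzmann–Gibbs principle for the dynamics.

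## 1. Introduction

The large-scale description of a randomly growing interface has two levels. Under hyperbolic scaling, the height follows a Hamilton–Jacobi equation $\partial_t\phi+v(\nabla\phi)=0$. The fluctuations around this profile are carried along the characteristics, and they relax only on a longer time scale. In two space dimensions, Wolf [Wo] predicted that this second level depends on the signature of the Hessian of $v$. When the signature is $(+,-)$, which defines the AKPZ class, the non-linearity should be irrelevant and the fluctuations should follow the stochastic heat equation
$$\partial_tu=\nu\Delta u+\text{white noise}.\tag{1.1}$$
In particular, a fluctuation of wavelength $N$ should relax in a time of order $N^2$.

The basic lattice model in this class is the interlaced particle process of Borodin and Ferrari [BF]. Its hydrodynamic limit was proved by Legras and Toninelli [LT] before shocks or for convex data, and by Lerouvillois and Toninelli [LeT] in general. The Gibbs measures $\pi_\rho$ on lozenge tilings are stationary [T], and the variance of the height increment at a point grows at most logarithmically [T, CFT]. These facts, and the Gaussian limits of [BF, BCT], supported the expectation stated in [LT, CFT] that (1.1) is the scaling limit. None of them, however, determines how fast the fluctuations of this model relax along the characteristics.

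Our main result, Theorem 3.1, is that the relaxation time at wavelength $N$ is
$$T_N=\frac{N^2}{\sqrt{\log N}},$$
up to powers of $\log\log N$. Before this time the fluctuation field is only transported. After it, the field is uncorrelated, in a time-averaged sense, with every function of the initial configuration. In particular, the diffusively rescaled field tends to zero when integrated in time, so it does not converge to (1.1). The model has no small parameter, and every non-extremal slope is allowed.

### 1.1. Comments on the result and on related literature

The closest earlier work is that of Cannizzaro, Erhard and Toninelli [CET]. They proved $\sqrt{\log t}$ superdiffusivity, also up to powers of $\log\log t$, for the regularized continuum AKPZ equation, and asked whether discrete growth models behave in the same way. Their method descends from the resolvent hierarchy of [LQSY] and from Yau's $(\log t)^{2/3}$ law for the two-dimensional exclusion process [Y]. In the universality class of the latter, full scaling limits are now known [CMT, M]. We do not obtain a scaling limit. It is natural to conjecture that (1.1) appears on the time scale $T_N$, and this remains open.

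All these works use a Gaussian or product invariant measure, and an orthogonal expansion on which the generator acts explicitly. Here the invariant measure has hard constraints and critical correlations, and we know of no such expansion. We proceed in three steps instead.

First, we show that $\pi_\rho$ conditioned on a typical boundary configuration has an inverse Kasteleyn matrix close to the unconditioned one. This gives an expansion of conditional expectations with the optimal powers of the distance. (For unconditioned fluctuations of local patterns, see [Bo].)

Second, we combine this expansion with the spectral gap estimate of [LRS, Wi]. We can then replace the microscopic current by a quadratic function of the averaged slope. This is a second-order Boltzmann–Gibbs principle, in the spirit of the one-dimensional one of Gonçalves and Jara [GJ].

Third, we construct approximate correctors out of products of fields that live on widely separated scales. Their coefficients solve a discrete form of the equation $d\nu/d\log r=\beta/\nu$, which is the source of the square root. This recursion is the counterpart of the one in [CET]. The idea of building correctors scale by scale comes from work on diffusion in the curl of the free field [CMOW, ABK].

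### Organization of the article

Section 2 defines the model and Section 3 states the result. Section 4 contains the estimates on conditioned Gibbs measures, and Section 5 the Boltzmann–Gibbs principle. The correctors are built in Section 6, and the theorem is proved in Section 7.

## 2. Model

### 2.1. Configuration space and dynamics

We use the coordinates of [LT]. Put $e=e_1+e_2$. Let $\Omega$ be the set of functions $h:\mathbb Z^2\to\mathbb Z$ whose increments in the directions $e_1,e_2,e$ belong to $\{0,1\}$. A *line* is a set $x+\mathbb Ze$, and a *segment* is a finite interval of a line. There is a particle between $x$ and $x+e$ when $h(x+e)=h(x)$. Particles on neighboring lines are interlaced.

Each particle jumps at rate $1$ to each position on its left that is allowed by the interlacing. In terms of $h$, each segment $I$ with $h-1_I\in\Omega$ is lowered at rate $1$. Write $1_I^\pm$ for the indicator of $h\pm1_I\in\Omega$, and set
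$$Lf=\sum_I1_I^-\,[f(h-1_I)-f(h)],\qquad L^*f=\sum_I1^+_I\,[f(h+1_I)-f(h)].$$
Observables always depend on height differences only. We write $\tau_xf(h)=f(h(\cdot+x))$ and $h(\psi)=\sum_x\psi(x)h(x)$.

### 2.2. Stationary measures

The triangles $\mathrm b_x=\{x,x+e_1,x+e\}$ and $\mathrm w_x=\{x,x+e_2,x+e\}$ are the black and white vertices of a hexagonal lattice. The neighbors of $\mathrm b_x$ are the $\mathrm w_{x+s_i}$, where $s_1=-e_2$, $s_2=e_1$, $s_3=0$. The variables
$$n_1(x)=h(x+e_1)-h(x),\quad n_2(x)=h(x+e)-h(x+e_1),\quad n_3=1-n_1-n_2$$
are the indicators of these three edges in a perfect matching.

Fix $\rho=(\rho_1,\rho_2)$ such that $\rho_1$, $\rho_2$ and $\rho_3=1-\rho_1-\rho_2$ are positive. Let $a_i=\sin\pi\rho_i$ and $\mathcal K(\mathrm b_x,\mathrm w_{x+s_i})=a_i$. The matrix $\mathcal K$ has the inverse
$$G(\mathrm w_x,\mathrm b_y)=G(x-y)=\int_{[-\pi,\pi]^2}\frac{e^{ik\cdot(x-y)}}{P(k)}\frac{dk}{(2\pi)^2},\qquad P(k)=\sum_ja_je^{ik\cdot s_j}.$$
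The measure $\pi_\rho$ is defined [KOS, Ke] by
$$\pi_\rho\big(\text{the edges }(b_1,w_1),\dots,(b_m,w_m)\text{ are present}\big)=\prod_i\mathcal K(b_i,w_i)\,\det G(w_i,b_j).\tag{2.1}$$
The symbols $\mathbb E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\pi_\rho$ or to the stationary process. Put $\hat h(x)=h(x)-\rho\cdot x$ and $\hat n_i=n_i-\rho_i$. Define the currents $J^\pm=\sum_{I\ni0}1_I^\pm$ and $J=(J^++J^-)/2$. We use the following known facts.

**(G1)** Given the heights outside a finite set, $\pi_\rho$ is uniform on their admissible extensions [KOS].

**(G2)** One has $\mathbb E1_I^\pm\le Ce^{-|I|}$ [T, Lemma A.1].

**(G3)** For non-zero $\varphi\in C_c^\infty$ with zero integral, the variance of $N^{-2}\hat h(\varphi(\cdot/N))$ has a finite positive limit [Ke].

**(G4)** The process $(h_t)$ started from $\pi_\rho$ is well defined and its gradients are stationary [T, LT]. Moreover [T, CF],
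$$\mathbb EJ^\pm=v(\rho)=\frac{a_1a_2}{\pi a_3}.$$

The characteristic velocity is $\mathbf c=\nabla v(\rho)=(a_2^2,a_1^2)/a_3^2$.

### 2.3. Generator and flows

A *flow* is a family $\Phi=(\Phi_I)$ of observables with $\Phi_I=1^-_I\Phi_I$. Its norm is given by $\|\Phi\|^2=\sum_I\mathbb E\Phi_I^2$. Set
$$d_If=1_I^-[f(h)-f(h-1_I)],\qquad \operatorname{div}\Phi(h)=\sum_I[\Phi_I(h)-\Phi_I(h+1_I)],$$
where terms involving a configuration outside $\Omega$ are zero. By (G1), $\langle\operatorname{div}\Phi,f\rangle=\langle\Phi,df\rangle$. Let $S=(L+L^*)/2$ and $A=(L-L^*)/2$. Direct computation gives
$$Sf=-\tfrac12\operatorname{div}df,\qquad A(fg)=fAg+gAf+\tfrac12\operatorname{div}(df\,dg),\tag{2.2}$$
$$f\operatorname{div}\Phi-\operatorname{div}(f\Phi)=\sum_I(\Phi_I\,d_If)(h+1_I).\tag{2.3}$$

**Lemma 2.1.** *Let $P_t$ be the semigroup on $L^2(\pi_\rho)$. Local functions belong to the domains of its generator and of the adjoint, which act on them as $L$ and $L^*$. For $u$ in the domain of the generator, $\|du\|^2\le-2\langle u,Lu\rangle$. The same holds for the adjoint.*

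*Proof.* Let $f$ be local and $g$ bounded. Summing over the jumps of $f(h_s)$ and using (G1),
$$\mathbb E[(f(h_t)-f(h_0))g(h_t)]=-\sum_I\int_0^t\mathbb E\big[d_If(h)\,P_{t-s}g(h-1_I)\big]ds=-\int_0^t\langle L^*f,P_sg\rangle ds.$$
This is the claim for $L^*$. The claim for $L$ is Dynkin's formula.

Next let $\Phi$ be a bounded flow on finitely many segments. Let $\mathcal M_t$ be the compensated sum of $\Phi_I(h_{s-})$ over the jumps up to time $t$. Then $\mathbb E\mathcal M_t^2=t\|\Phi\|^2$ and
$$\mathbb E[(u(h_t)-u(h_0))\mathcal M_t]=-\int_0^t\langle\Phi,dP_su\rangle ds.$$
By Cauchy–Schwarz, $\|du\|^2\le\liminf_{t\to0}2t^{-1}\langle u,u-P_tu\rangle$. This gives both inequalities. ∎

By closure, the first claim extends to polynomials in the gradients with rapidly decreasing coefficients.

## 3. Main result: superdiffusivity

Let $\varphi\neq0$ be a real function with Fourier transform in $C_c^\infty(\mathbb R^2\setminus\{0\})$. The fluctuation field in the characteristic frame is
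$$X_t=\frac1{N^2}\sum_x\varphi\Big(\frac{x-\mathbf ct}N\Big)h_t(x).$$
For large $N$ this is a centered function of the gradients, with variance of order one. Recall that $T_N=N^2/\sqrt{\log N}$.

**Theorem 3.1.** *Fix $\rho$, $\varphi$ and $\epsilon>0$, and start the process from $\pi_\rho$. There is $C<\infty$ such that the following holds for all large $N$, with $K=(\log\log N)^C$.*

*(i) For $N^\epsilon\le t\le N^2$,*
$$\mathbb E(X_t-X_0)^2\le K\frac t{T_N},\qquad \frac1t\int_0^t\mathbb E(X_s-X_0)^2\,ds\ge\frac1C\min\Big(1,\frac t{KT_N}\Big).$$

*(ii) For every $g\in L^2(\pi_\rho)$,*
$$\int_0^{N^2\log N}\operatorname{Cov}\big(X_t,g(h_0)\big)^2dt\le K\,T_N\,\|g\|^2.$$

For (1.1) with a fixed stationary law, $\mathbb E(X_t-X_0)^2$ is of order $\nu t/N^2$ until it saturates. Part (i) therefore says that the effective diffusivity at time $t$ is $\sqrt{\log t}\,(\log\log t)^{O(1)}$.

**Corollary 3.2.** *For every bounded, compactly supported $\psi$,*
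$$\int_0^\infty\psi(s)X_{N^2s}\,ds\to0\quad\text{in }L^2.$$
*In particular, the diffusively rescaled field does not converge to a stationary solution of (1.1).*

Indeed, by (ii) with $g=X_0$, the variance of this integral is $O((KT_N/N^2)^{1/2})$.

## 4. Conditioned Gibbs measures

### 4.1. A few notations

Put $\ell=\log N$. All lengths below are at most $e^{2\ell^2}$. The constants $C,c>0$ may change from line to line. We write $U\lesssim V$, or $U=O^*(V)$, for $|U|\le\ell^CV$. A quantity is *tiny* if it is $O(e^{-c\ell^4})$. For random $U$, the bound $U\lesssim V$ is meant outside an event of tiny probability.

Up to a tiny error in $L^2$, all the observables we integrate are bounded by $e^{C\ell^3}$, and our sums have at most $e^{C\ell^3}$ terms. Hence bounds $U\lesssim V$ pass to $L^2$ norms and to conditional expectations, and tiny errors stay tiny. We omit such errors. In particular, by (G2), we ignore segments longer than $\ell^4$.

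An observable has *range* $r$ if it depends only on the gradients in the ball of radius $r$ about $0$. A flow has range $r$ if all its components do and they vanish for segments outside that ball.

The zeros of $P$ are $\pm k^0$, with $k^0=(\pi+\pi\rho_1,\pi+\pi\rho_2)$. Put $\chi(x)=e^{ik^0\cdot x}$. The characters $\chi^2$ and $\chi^4$ are non-trivial. The numbers $\omega_i=a_i\chi(s_i)$ sum to zero, and they equal
$$\omega_1=-a_1e^{-i\pi\rho_2},\qquad\omega_2=-a_2e^{i\pi\rho_1},\qquad\omega_3=a_3.$$
With $\mathbf u=(\omega_2,-\omega_1)$ we have $P(k^0+k)=i\mathbf u\cdot k+O(k^2)$. Define
$$\bar\partial=\mathbf u\cdot\nabla,\qquad\partial=\bar{\mathbf u}\cdot\nabla,\qquad\Delta=\partial\bar\partial,\qquad z(x)=\omega_1x_1+\omega_2x_2.$$
Then $\bar\partial z=0$ and $\varpi:=\partial z=-2ia_1a_2a_3$. For frequencies we use the Euclidean norm $|k|:=|\mathbf u\cdot k|$.

A function is *Gevrey at scale $r$, of size $B$,* if $|\nabla^nf|\le BC^n(n!)^Cr^{-n}$ for all $n$. The Fourier transform of a compactly supported Gevrey function has stretched exponential decay.

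Fix a small $k_0$. Let $\hat\theta$ be a Gevrey, non-increasing function of $|k|$, equal to $1$ for $|k|\le k_0$ and to $0$ for $|k|\ge2k_0$. Put $\theta_r=r^{-2}\theta(\cdot/r)$ and $\theta_r*V=\sum_x\theta_r(x)\tau_xV$. Such kernels can be truncated at distance $r\ell^C$. A function $x\mapsto W_x$ is *$r$-slow* if its frequencies lie in $|k|\le k_0/r$. In that case
$$\sum_xW_x\tau_xV=\sum_xW_x\tau_x(\theta_r*V).\tag{4.1}$$
Derivatives of $\hat h$ are those of the smooth function $\theta_1*\hat h$, taken at the origin if no point is given.

We will use the following consequence of Taylor's formula. Let $f$ be Gevrey at scale $r\ge\ell^C$, of size $e^{O(\ell^4)}$. On balls of radius $r\ell^{-C}$, it is within $e^{-\ell^5}$ of a polynomial of degree $2\ell^5$. Therefore:

**(E)** For $r'=r\ell^{-C}$ with $C$ large, convolution with the truncated $\theta_{r'}$ preserves $f$ and annihilates $\chi^{\pm2}f$ and $\chi^{\pm4}f$, up to $O(e^{-\ell^5/2})$.

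### 4.2. Some preliminary results

**Lemma 4.1.** *There is a function $G_+$ on $\mathbb R^2$ such that $G-2\operatorname{Re}(\chi G_+)$ and $\mathcal K(\chi G_+)$ have stretched exponential decay on $\mathbb Z^2$, and $\sum_x\bar\chi\,\mathcal K(\chi G_+)=1$. The function $(t,X)\mapsto t^{-1}G_+(X/t)$ is Gevrey for $t\in[0,1]$ and $X$ in compact subsets of $\mathbb R^2\setminus\{0\}$. At $t=0$ it equals $1/(2\pi i\,z(X))$.*

*Proof.* Let $G_+$ have Fourier transform $\zeta(k)/P(k^0+k)$, where $\zeta$ is a Gevrey cutoff near $0$. The first statements follow, since the corresponding symbols are Gevrey on the torus. Next,
$$t^{-1}G_+(X/t)=\int e^{ik\cdot X}\frac{t\,\zeta(tk)}{P(k^0+tk)}\frac{dk}{(2\pi)^2}.$$
Near $k=0$, the integrand and its derivatives in $(t,X)$ have an integrable singularity. On the dyadic shell $|k|\asymp2^j$, taking $n$ such derivatives costs $(C2^j)^n(n!)^C$, while the oscillation in $k$ gains $\exp(-c2^{cj})$. Summing over $j$ gives Gevrey bounds. At $t=0$ we obtain the fundamental solution of $\bar\partial$, which is $1/(2\pi iz)$. ∎

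If $\mathcal K\phi=0$ on the support of a cutoff $\vartheta$, we have the Cauchy formula
$$\vartheta\phi=G\,[\mathcal K,\vartheta]\,\phi.\tag{4.2}$$
When $\vartheta$ varies on scale $\sigma$, the entries of $[\mathcal K,\vartheta]$ are $O(1/\sigma)$.

**Lemma 4.2.** *Let $Y,Y'$ be of the form $\sum_{i,\,|x|\le Cr}\alpha_i(x)\hat n_i(x)$ with $|\alpha_i|\le1/r$. Then $Y\lesssim1$. If $R\ge r$ and $\psi\lesssim R^{-2}$ is supported in $|x|\lesssim R$, then*
$$\sum_x\psi(x)\,\tau_x(YY'-\mathbb EYY')\lesssim r/R.$$

*Proof.* Consider $m\ge2$ such variables, translated by $rj_1,\dots,rj_m$. By (2.1), their joint cumulant is a sum of at most $(Cm)^m$ traces of alternating products. The factors are the edge kernel, which is $O(1/(1+\mathrm{distance}))$, and products of the coefficient functions. Using Hilbert–Schmidt norms, each trace is at most
$$(C\log2r)^m\prod(1+|j_a-j_{a'}|)^{-1},$$
where the product runs over consecutive pairs in some cyclic order. In particular $\|Y\|_{L^p}\le(Cp\log2r)^C$.

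Now let $j$ range over a box of side $n$, and let $|c_j|\le1$. For even $p$, expand the $p$-th absolute moment of $\sum_jc_j\tau_{rj}(YY'-\mathbb EYY')$ in cumulants. Each term defines a multigraph on the $p$ summation indices, which is a union of closed walks. Because of the centering, every component has at least two vertices. So every component has a spanning subgraph made of a cycle of length at least two with trees attached.

The matrix $(1+|j-j'|)^{-1}$ has row sums $O(n)$ and Hilbert–Schmidt norm $O(n\log 2n)$. The sum over the indices is therefore at most $(Cn\log2n)^p$. To conclude, take $p\asymp\ell^4$ and split the sum over $x$ into residue classes modulo $r$. ∎

### 4.3. The conditioned inverse Kasteleyn matrix

Let $\Lambda$ be a finite set of vertices of the hexagonal lattice, and $\eta_\Lambda$ the set of dimers covering it. Let $\mathcal W$ and $\mathcal B$ be the white and black endpoints of these dimers. Given $\eta_\Lambda$, formula (2.1) holds for the remaining edges, with $G$ replaced by the Schur complement
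$$G^\Lambda=G+f^\Lambda,\qquad f^\Lambda=-G(\cdot,\mathcal B)\,H\,G(\mathcal W,\cdot),\qquad H=G(\mathcal W,\mathcal B)^{-1}.\tag{4.3}$$

**Lemma 4.3.** *For all $\Lambda,w,b$ one has $\mathbb E|G^\Lambda(w,b)|\le C$. If $w$ and $b$ lie on a common face, then $\mathbb E|G^\Lambda(w,b)|\le|G(w,b)|$.*

*Proof.* We use the standard transfer matrix approximation of $\pi_\rho$. Close each line into a ring of $m$ sites. The vacant edges of type 3 form non-intersecting paths, whose one-step matrix has symbol $\mathsf t(p)=(a_1+a_2e^{ip})/a_3$.

The transfer matrix $T_k$ for $k$ paths has non-negative entries. It is the $k$-th exterior power of the one-step matrix, with periodic boundary condition for odd $k$ and antiperiodic for even $k$. In particular it is normal.

Let $k$ be the number of $p\in2\pi\mathbb Z/m$, modulo $2\pi$, with $|\mathsf t(p)|>1$. This number is odd. Take a cylinder with $k$ paths, and let first its length and then $m$ tend to infinity. Its inverse Kasteleyn matrix becomes a Riemann sum for $G$, and then $G$ itself. Also $\|T_{k\pm1}\|\le(1+o(1))\|T_k\|$, because the periodic and antiperiodic sums of $\log_+|\mathsf t|$ differ by $o(1)$.

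On the cylinder, Jacobi's identity expresses $\mathbb P(\eta_\Lambda)G^\Lambda(w,b)$ as a signed weighted count of matchings, divided by the partition function. The matchings counted are those that leave $w,b$ uncovered and contain $\eta_\Lambda$. If $w,b$ lie on a common face, all signs agree, which gives the second claim.

In general, drop the signs and sum over $\eta_\Lambda$. For a long cylinder, the result is at most a constant times a matrix element of $(T_{k\pm1}/\|T_k\|)^n$, for some $n\ge0$. The two vectors in this matrix element are obtained from the unit Perron vector of $T_k$ by adding or removing a path at a given site. Their norms are at most one. ∎

We now improve this crude bound to the optimal one.

**Proposition 4.4.** *There is $C_0$ with the following property. Let $\sigma\ge\ell^{C_0}$, and suppose that $\Lambda$ lies either outside the ball of radius $\sigma\ell^{C_0}$ or inside the ball of radius $\sigma\ell^{-C_0}$. Then, outside an event of tiny probability,*
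$$|f^\Lambda(x,y)|\le C/\sigma\qquad\text{for }\ \sigma/2\le|x|,|y|\le4\sigma.$$

*Proof.* **Step 1: separation of frequencies.** We have $H=-\mathcal Kf^\Lambda\mathcal K$. By Lemma 4.3, we may assume that its entries are at most $e^{\ell^4}$. Insert Lemma 4.1 in (4.3). If $x,y$ are at distance at least $c\sigma$ from each other and from $\Lambda$, then
$$G^\Lambda(x,y)=\sum_{a,b=\pm1}\chi(x)^a\chi(y)^{-b}G_{ab}(x,y)+O(e^{-\ell^5}).$$
The $G_{ab}$ are Gevrey at scale $\sigma$, of size $e^{C\ell^4}$. Each summand is annihilated by $\mathcal K$ in either variable, up to the same error. Consequently, up to a negligible error,
$$\operatorname{Cov}(n_i(x),n_3(y)\mid\eta_\Lambda)=-a_ia_3G^\Lambda(x+s_i,y)G^\Lambda(y,x)=\sum_{\mu,\nu\in\{0,\pm2\}}\chi(x)^\mu\chi(y)^\nu p_{\mu\nu}(x,y).$$
By (E), $p_{\mu\nu}(x,y)=\operatorname{Cov}(Y,Y'\mid\eta_\Lambda)$. Here $Y$ is the average of $\chi^{-\mu}\hat n_i$ around $x$ with kernel $\theta_{\sigma\ell^{-C}}$, and $Y'$ is the corresponding average of $\chi^{-\nu}\hat n_3$ around $y$. Lemma 4.2 gives $p_{\mu\nu}\lesssim\sigma^{-2}$.

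**Step 2: the covariance is almost unchanged.** Let $p^0_{\mu\nu}$ correspond to $\Lambda=\emptyset$. We claim that, for $|x|,|y|,|x-y|\asymp\sigma$,
$$|p_{\mu\nu}(x,y)-p^0_{\mu\nu}(x,y)|\le\ell^{C-C_0}\sigma^{-2},\tag{4.4}$$
where $C$ does not depend on $C_0$.

Suppose first that $\Lambda$ lies outside the ball of radius $R=\sigma\ell^{C_0}$. The function $x'\mapsto p_{\mu\nu}(x+x',y+x')$ is Gevrey at scale $R$. By (E), we may average it with $\theta_{R\ell^{-C}}$. By Lemma 4.2, the corresponding average of translates of $YY'$ is within $O^*(1/(\sigma R))$ of its mean. The conditional means of the translates of $Y$ and $Y'$ are frequency components of $\mathbb E[\hat n_i\mid\eta_\Lambda]$. These components can also be extracted with $\theta_{R\ell^{-C}}$, so they are $O^*(1/R)$. This proves (4.4).

Suppose now that $\Lambda$ lies in the ball of radius $r=\sigma\ell^{-C_0}$. By (4.3) and Lemma 4.1, the function
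$$t\mapsto t^{-2}\,(p_{\mu\nu}-p^0_{\mu\nu})\big(x/(\sigma t),\,y/(\sigma t)\big)$$
is Gevrey at scale $1/r$, of size $e^{C\ell^4}$, and vanishes at $t=0$. On $[0,t_0]$, with $t_0=\ell^{-C}/r$, it is within $e^{-\ell^5}$ of a polynomial of degree $2\ell^5$. By Step 1, it is $O^*(1)$ at the points of a net of mesh $t_0\ell^{-11}$. Markov's inequality for polynomials then shows that the derivative of this polynomial is $O^*(r)$ on $[0,t_0]$. Evaluating at $t=1/\sigma$ gives (4.4).

**Step 3: rigidity.** Take $C_0$ large. The rest of the argument is deterministic. Fix $y$, and let $x$ range over
$$\mathcal U=\{\sigma/20<|x|<20\sigma,\ |x-y|>\sigma/20\}.$$
Define
$$\alpha(x)=\sum_b\chi(y)^{-b}G_{+b}(x,y),\qquad\alpha'(x)=\sum_a\chi(y)^aG_{a-}(y,x).$$
Then $G^\Lambda(\cdot,y)=2\operatorname{Re}(\chi\alpha)$. Up to $O(e^{-\ell^5})$,
$$\sum_i\omega_i\,\alpha(x+s_i)=0,\qquad\sum_i\bar\omega_i\,\alpha'(x-s_i)=0.$$
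Put $\phi=z(x-y)\alpha$ and $\phi'=-4\pi^2\,\overline{z(x-y)}\,\alpha'$. The terms with $\mu=2$ in (4.4) give
$$\phi(x+s_i)\,\phi'(x)=1+o(1),\qquad i=1,2,3.\tag{4.5}$$
Thus $|\phi|,|\phi'|\ge e^{-C\ell^4}$, and neighboring values of $\phi$, or of $\phi'$, have ratio $1+o(1)$.

We make the following observation. Suppose that $\phi/\phi(x_0)$ and its inverse are locally bounded on some diverging length scale. By (4.2), $\phi/\phi(x_0)$ is, up to $o(1)$, a holomorphic function of $z$ plus $\chi^{-2}$ times a function that is smooth on this scale. The second term is $o(1)$, because the lattice increments are $o(1)$. So, along a subsequence, the rescaled function converges locally uniformly to a holomorphic one. In the same way, $\phi'/\phi'(x_0)$ converges to an antiholomorphic function. By (4.5) the product of the two limits is $1$, so both are constant.

Let $D(x)$ be the distance from $x$ to the complement of $\mathcal U$. Let $s(x)\le D(x)/2$ be the largest radius of a ball about $x$ on which $|\phi/\phi(x)-1|\le1/2$. Suppose that $\min s/D\to0$ along some sequence, with the minimum attained at $x_0$. Then $s(x_0)\to\infty$. By minimality, $s\ge s(x_0)/2$ within any fixed multiple of the distance $s(x_0)$ from $x_0$. The observation therefore applies at scale $s(x_0)$, and it contradicts the maximality of $s(x_0)$.

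Hence $s\ge cD$, and the observation applies at scale $\sigma$. It shows that, away from the boundary of $\mathcal U$,
$$\alpha=\lambda\,(1+o(1))\,\bar\chi(y)\,G_+(\cdot-y)$$
for some number $\lambda$.

**Step 4: the residue.** Let $\vartheta$ be a cutoff equal to $1$ for $|x-y|\le\sigma/8$ and to $0$ for $|x-y|\ge\sigma/4$. Consider the functional
$$\alpha\mapsto\sum_x\alpha(x)\sum_i\omega_i\,\vartheta(x-s_i).$$
It involves only the annulus where $\vartheta$ varies, and it is bounded by $C\sigma\sup|\alpha|$. It takes the same value $\bar\chi(y)(1+o(1))$ on $\alpha$ and on $\bar\chi(y)G_+(\cdot-y)$, because their difference solves the discrete equation in the whole disc. So $\lambda\to1$.

We conclude that $|G^\Lambda(x,y)|\le C/\sigma$ for $|x-y|\ge\sigma/10$. For $x$ closer to $y$, apply (4.2) to $f^\Lambda(\cdot,y)$. ∎

### 4.4. Mixing

Let $\mathbb E_R$ denote conditional expectation given the heights outside the ball of radius $R\ell^{C_1}$, where $C_1$ is large and fixed. To estimate it, we condition further on $\eta_\Lambda$, where $\Lambda$ is a ring just inside this ball. By (G1) and Jensen's inequality, it suffices to bound $\mathbb E'=\mathbb E[\,\cdot\mid\eta_\Lambda]$.

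Apply Proposition 4.4, and then (4.2) in both variables. For $|x|,|y|\le R\ell^{C_1/2}$ we obtain
$$f^\Lambda(x,y)=\sum_{a,b}\chi(x)^a\chi(y)^{-b}f_{ab}(x,y),\qquad\nabla^nf_{ab}\lesssim R^{-1-n},\qquad\bar\partial_xf_{++},\ \bar\partial_yf_{++}\lesssim R^{-3},\tag{4.6}$$
for each fixed $n$.

**Proposition 4.5.** *Let $V$ have range $r$. There is $\mathsf b(V)\in\mathbb R^2$ with $\mathsf b(V)\lesssim r\|V\|$ such that, for $r\le R\le e^{\ell^2}$,*
$$\|\mathbb E_RV-\mathbb EV\|\lesssim\frac rR\|V\|,\qquad\big\|\mathbb E_R\,\theta_R*\big(V-\mathbb EV-\mathsf b(V)\cdot\nabla\hat h\big)\big\|\lesssim\frac{r^2}{R^2}\|V\|.$$

*Proof.* Let $\Lambda'$ be the set of vertices within distance $r+2$ of $0$. Let $\mathcal W,\mathcal B,H$ now refer to $\Lambda'$. By (2.1),
$$\frac{\pi_\rho(\eta_{\Lambda'}\mid\eta_\Lambda)}{\pi_\rho(\eta_{\Lambda'})}=\det\big(1+Hf^\Lambda(\mathcal W,\mathcal B)\big).$$
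Let $s=Cr\ell^{C_0}$, and let $\vartheta$ decrease from $1$ to $0$ between the radii $s$ and $2s$. Then
$$\vartheta f^\Lambda\vartheta=-G[\mathcal K,\vartheta]f^\Lambda[\mathcal K,\vartheta]G.$$
By cyclicity and (4.3), the determinant equals
$$\det(1+\Gamma f^\Lambda),\qquad\Gamma=[\mathcal K,\vartheta]\,f^{\Lambda'}\,[\mathcal K,\vartheta].$$
The matrix $\Gamma$ depends only on $\eta_{\Lambda'}$ and is supported on $O(s^2)$ vertices. By Proposition 4.4, we may discard a tiny set of configurations $\eta_{\Lambda'}$ and assume that its entries are $O(s^{-3})$.

Hence $|\operatorname{Tr}(\Gamma f^\Lambda)^n|\le(Cs\sup|f^\Lambda|)^n$, where the supremum is over the ball of radius $3s$. For $C_1$ large, the quantity in parentheses is at most $r/(2R)$. Using (4.6), the determinant equals
$$1+\sum_{a,b}\Gamma_{ab}\,f_{ab}(0,0)+O^*(r^2/R^2),$$
where $\Gamma_{ab}\lesssim r$ depends only on $\eta_{\Lambda'}$.

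The same computation applies to translates. With $V_{ab}=\mathbb E[V\Gamma_{ab}]$, it gives
$$\mathbb E'\tau_xV=\mathbb EV+\sum_{a,b}V_{ab}\,\chi(x)^{a-b}f_{ab}(x,x)+O^*(\|V\|r^2/R^2).$$
The first bound follows. For the second, sum against $\theta_R(x)$. The terms with $a\ne b$ gain a factor $1/R$ by summation by parts. The remaining terms add up to $2\operatorname{Re}(V_{++}f_{++})$. The corresponding term for $\partial_i\hat h$ is $2\operatorname{Re}(\omega_if_{++})$. We therefore define the real vector $\mathsf b$ by $\mathsf b_1\omega_1+\mathsf b_2\omega_2=V_{++}$. ∎

Conditioning outside two disjoint balls gives $\operatorname{Cov}(V,\tau_xV)\lesssim\|V\|^2r^2/(r+|x|)^2$. Hence, for deterministic $\psi$,
$$\Big\|\sum_x\psi(x)\,\tau_x(V-\mathbb EV)\Big\|^2\lesssim r^2\|V\|^2\sum_x\psi(x)^2.\tag{4.7}$$

### 4.5. The current to second order

Define
$$\hat J=J-v(\rho)-\mathbf c\cdot\nabla\hat h,\qquad Q^{(r)}=\operatorname{Re}\big[\gamma\,(\theta_r*\partial\hat h)^2\big],\qquad\gamma=-\pi a_3^{-3}e^{i\pi(\rho_1-\rho_2)}.$$
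One can check that $Q^{(r)}$ is half the Hessian of $v$, evaluated on $\theta_r*\nabla\hat h$.

**Proposition 4.6.** *For $1\le R\le e^{\ell^2}$ and $2\le r\le R$,*
$$\|\mathbb E_R\,\theta_R*\Delta\hat h\|\lesssim R^{-3},\qquad\|\mathbb E_R\,\theta_R*\hat J\|\lesssim R^{-2},$$
$$\big\|\mathbb E_R\,\theta_R*\big(\hat J-Q^{(r)}+\mathbb EQ^{(r)}\big)\big\|\lesssim R^{-2}\Big(\frac rR+\frac R{r^2}\Big).$$

*Proof.* We first prove a conditional version of the identity of Chhita and Ferrari [CF]. Up to a tiny error,
$$\mathbb E'\tau_xJ^\pm=-\frac{a_1a_2}{a_3}\,G^\Lambda(x-e_2,\,x-e_1).\tag{4.8}$$
The vertices $\mathrm w_{x-e_2}$ and $\mathrm b_{x-e_1}$ are opposite on a face. So $-G^\Lambda(x-e_2,x-e_1)$ is the relative weight of the matchings of the interior of $\Lambda$ that leave these two vertices uncovered.

Suppose that a segment $I\ni x$, with left end $y_0$, can be lowered. Then for each $y\in I$ the dimers $\mathrm b_{y-e_1}\mathrm w_{y-e}$ and $\mathrm b_{y-e}\mathrm w_{y-e_2}$ are present. Remove them for $y$ from $y_0$ to $x$. Add $\mathrm b_{y-e_1}\mathrm w_y$ and $\mathrm b_y\mathrm w_{y-e_2}$ for $y$ from $y_0$ to $x-e$, and add $\mathrm b_{y_0-e}\mathrm w_{y_0-e}$. This produces such a matching and multiplies the weight by $a_3/(a_1a_2)$.

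The map is injective, since $I$ is delimited by the two particles closest to $x$. This proves "$\le$" in (4.8) for $J^-$, and $J^+$ is symmetric. A residue computation gives $G(e_1-e_2)=-1/\pi$. By Lemma 4.3, the right side of (4.8) has mean at most $v(\rho)$. By (G4), the two sides therefore differ by a tiny amount.

Put $f_0(x)=f_{++}(x,x)$. By (4.6), there is a function $T\lesssim R^{-2}$, smooth on scale $R$, such that
$$f_{++}(x+s/2,\,x-s/2)=f_0(x)+T(x)z(s)+O^*\big((1+|s|^2)R^{-3}\big).$$
Terms that oscillate in $x$ become $O^*(R^{-3})$ after averaging with $\theta_R$, and we drop them. With errors $O^*(R^{-3})$,
$$\mathbb E'\partial_i\hat h(x)=2\operatorname{Re}\,\omega_i\big[f_0(x-e/2)+Tz(s_i)\big],$$
$$\mathbb E'\tau_xJ-v(\rho)=-2\operatorname{Re}\,\frac{\omega_1\omega_2}{\omega_3}\big[f_0(x-e/2)+Tz(s_1+s_2)\big].$$
The leading term of $\mathbb E'\partial\hat h$ is thus $\varpi f_0$. Since $\bar\partial f_0\lesssim R^{-3}$, the first bound follows. Next, $\mathbf c_1\omega_1+\mathbf c_2\omega_2=-\omega_1\omega_2/\omega_3$, so the terms with $f_0$ cancel in $\hat J$. What remains is
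$$\mathbb E'\tau_x\hat J=2\operatorname{Re}\big[(\mathbf c_1\omega_1^2-\mathbf c_2\omega_2^2)\,T\big]=\operatorname{Re}\Big[\frac{\gamma\varpi^2}{\pi i}\,T\Big].\tag{4.9}$$
This gives the second bound.

For the third, let $Z=\theta_r*\partial\hat h$. Its translates are treated in the same way. We have $Z=\sum\alpha_i(x)\hat n_i(x)$, where $\alpha_i=\bar{\mathbf u}_i\theta_r+O(r^{-3})$ has frequencies $O(1/r)$ and sum $\bar{\mathbf u}_i$. Note that $\sum\bar{\mathbf u}_i\omega_i=\varpi$ and $\sum\bar{\mathbf u}_i\bar\omega_i=0$.

Take two edges $(b,w)$ and $(b',w')$, with weights $a,a'$, and write $f=f^\Lambda$. Conditioning changes the mean of the product of their centered indicators by
$$aa'\big[f(w,b)f(w',b')-f(w,b')f(w',b)\big]-aa'\big[G(w,b')f(w',b)+f(w,b')G(w',b)\big].$$
If the edges coincide there is a further term $af(w,b)$, which contributes $O^*(r^{-2}R^{-1})$.

In the first bracket, freeze the $f_{ab}$ at $(0,0)$, at a cost $O^*(rR^{-3})$. Both products then sum to $\varpi^2f_0^2$, and they cancel.

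In the second bracket, replace the $f_{ab}$ by their first-order Taylor polynomials, at the same cost. In Fourier variables only the terms with $a=b$ survive, at frequencies within $O(1/r)$ of $\pm k^0$. There $1/P(k^0+k)=1/(i\mathbf u\cdot k)+O(1)$. This $O(1)$, the shifts $s_i$ and the corrections to $\alpha_i$ together cost $O^*(r^{-2}R^{-1})$. After they are removed, the term with $f_{--}$ vanishes, and we are left with
$$-2\varpi^2\iint\theta_r(x)\theta_r(y)\frac{f_{++}(y,x)}{2\pi i\,z(x-y)}\,dx\,dy=\frac{\varpi^2}{\pi i}\,T+O^*(rR^{-3}).$$
Comparison with (4.9) concludes the proof. ∎

## 5. A second-order Boltzmann–Gibbs principle

From now on, averaging scales are powers of $2$.

### 5.1. Writing observables as divergences

**Lemma 5.1.** *Suppose that $V$ has zero conditional mean given the heights outside a ball $B$ of radius $R\ge2$. Then $V=\operatorname{div}\Phi$ for a flow $\Phi$ on the segments of $B$, with*
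$$\|\Phi\|\le CR\|V\|,\qquad\sup|\Phi_I|\le R^C\sup|V|.$$

*Proof.* We follow Wilson's argument [Wi]. Fix the outside heights, and number the lines meeting $B$ by $l=1,\dots,n-1$, with $n\asymp R$. Let $E_l$ resample the heights on line $l$ in $B$. Under $E_l$ the particles of that line are independent, and each is uniform on an interval.

Give the sites of line $l$ the weight $\sin(\pi l/n)$, and consider two configurations that differ at one site of line $l$. Resampling line $l$ removes the difference. On each neighboring line, at most one endpoint of one interval differs, and it differs by one. Under the monotone coupling, resampling such a line creates a mean total difference of at most $1/2$.

By path coupling, the chain with generator $\sum_l(E_l-1)$ contracts the weighted distance at rate $1-\cos(\pi/n)\ge cR^{-2}$. Hence $V=\sum_l(u-E_lu)$, where $\sup|u|\le R^C\sup|V|$ and
$$\sum_l\|u-E_lu\|^2=\langle V,u\rangle\le CR^2\|V\|^2.$$
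Split $u-E_lu$ into orthogonal martingale increments, one for each particle. Let $y$ be the increment for a particle with $k$ available positions. Then $y$ is the divergence of the flow $dy/k$ on the moves of that particle, and this flow has norm at most $\|y\|$. Different particles use different moves, so the squared norms add. ∎

**Definition 5.2.** We write $|V|_R\lesssim\varepsilon$ if $V=\operatorname{div}\Phi+E$, where $\Phi$ and $E$ have range $\lesssim R$ and
$$R\|\Phi\|+R^2\|E\|\lesssim\varepsilon.$$
We write $[V]_R\lesssim\varepsilon$ if $|\theta_R*V|_R\lesssim\varepsilon$. The first property implies the second.

To pass to the moving frame, set
$$\mathcal TV=-\sum_x\mathbf c\cdot\nabla\theta(x)\,\tau_xV,\qquad\tilde A=A+\mathcal T.$$
The operator $\mathcal T$ is bounded and antisymmetric, and it commutes with $P_t$. When $x\mapsto\tau_xV$ is $1$-slow, it acts as the derivative in the direction $\mathbf c$. In particular, it obeys the Leibniz rule on all the polynomials used below. If $\sum\psi=0$, then
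$$\tilde A\,h(\psi)=-\sum_y\psi(y)\,\tau_y\hat J.\tag{5.1}$$

An observable is *neutral* if it is a combination of $\hat J$, $\Delta\hat h$, $\operatorname{div}\Phi$ and $\tilde AU$, where the coefficients, and the ranges and suprema of $\Phi$ and $U$, are at most $e^{\ell^{3/2}}$.

**Lemma 5.3.** *Let $2r\le R\le e^{\ell^2}$.*

*(a) Suppose that $V$ has range $\lesssim r$, that $\|V\|\lesssim\varepsilon r^{-2}$, and that $\|\mathbb E_s\theta_s*V\|\lesssim\varepsilon s^{-2}$ for $r\le s\le R$. Then $\theta_R*V=\operatorname{div}\Phi+\mathbb E_R\theta_R*V$ with $R\|\Phi\|\lesssim\varepsilon$. In particular $[\hat J]_R\lesssim1$ and $[\Delta\hat h]_R\lesssim1$.*

*(b) If $[V]_r\lesssim\varepsilon$, there are $\mathsf a\lesssim\varepsilon r^{-2}$ and $\mathsf b\lesssim\varepsilon r^{-1}$ such that $[V-\mathsf a-\mathsf b\cdot\nabla\hat h]_R\lesssim\varepsilon$ for all such $R$.*

*(c) If $V$ is neutral and $[V-\mathsf a-\mathsf b\cdot\nabla\hat h]_R\lesssim1$ for some $R\asymp e^{\ell^2}$, then $|\mathsf a|+|\mathsf b|\le e^{-\ell^2/2}$.*

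*Proof.* (a) Put $U_s=\mathbb E_s\theta_s*V$. Since $\theta_{2s}*\theta_s=\theta_{2s}$ and the conditioning balls are nested, $\mathbb E_{2s}\theta_{2s}*U_s=U_{2s}$. By Lemma 5.1,
$$\theta_{2s}*U_s-U_{2s}=\operatorname{div}\Phi_s,\qquad\|\Phi_s\|\lesssim\varepsilon/s.$$
The same holds for $\theta_r*V-U_r$. Each segment meets $O^*(s^2)$ translates of $\Phi_s$, so
$$\|\theta_R*\Phi_s\|\lesssim s\|\Phi_s\|/R.\tag{5.2}$$
Average all the identities except the last one with $\theta_R$, and add them. The two examples follow from Proposition 4.6.

(b) Write $\theta_r*V=\operatorname{div}\Phi+E$, and take $\mathsf a=\mathbb EE$ and $\mathsf b=\mathsf b(E)$. Use (5.2) for $\Phi$. By Proposition 4.5, part (a) applies to $E-\mathsf a-\mathsf b\cdot\theta_r*\nabla\hat h$.

(c) Taking means bounds $\mathsf a$. Let $R'=R\ell^C$ with $C$ large, and put
$$Y=\frac1{R'}\sum_y\psi(y/R')\,\hat n_3(y),$$
where $\psi$ is smooth and supported in $1<|y|<2$. By (2.1) and Lemma 4.1,
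$$R'\,\langle\theta_R*\partial_i\hat h,Y\rangle\to-\frac1{2\pi^2}\operatorname{Re}\Big[\omega_i\omega_3\int\psi\,z^{-2}\Big].$$
We can thus choose $\psi$ so that $\langle\theta_R*\mathsf b\cdot\nabla\hat h,Y\rangle\ge c|\mathsf b|/R'$. Divergences of range less than $R'/2$ are orthogonal to $Y$. It therefore suffices to show that
$$|\langle\theta_R*V,Y\rangle|\le e^{C\ell^{3/2}}R^{-2}.$$
For $\hat J$ and $\Delta\hat h$ this follows from (a). For $AU$, move $A$ onto $Y$. We have $\|AY\|\lesssim1/R$ by (4.7), and the first bound of Proposition 4.5 gives the other factor $1/R$. For $\mathcal TU$, use that same bound and the fact that $\nabla\theta_R$ has sum zero and total absolute mass $O(1/R)$. ∎

Two remarks will be used repeatedly. First, by (c), the terms $\mathsf a,\mathsf b$ in (b) can be dropped when $V$ is neutral, $R\le N^2$ and $1/N\le\varepsilon\le1$. Second, once $R$ exceeds the initial range, the range produced by (b) is $R\ell^C$ with a fixed $C$. So these exponents do not accumulate when (b) is iterated.

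**Lemma 5.4.** *Let $[V]_s\lesssim\varepsilon$ and $s\le R$. Let $W_x$ be observables of range $\lesssim R$, which are $s$-slow in $x$ and supported in $|x|\lesssim R$ up to tiny errors. Assume that $W_x\lesssim w$, and that $d_IW_x\lesssim w'$ when $I$ is within distance $O^*(s)$ of $x$. Then*
$$\Big|\sum_xW_x\tau_xV\Big|_R\lesssim\varepsilon R^4\,(ws^{-2}+w').$$

*Proof.* By (4.1), we can replace $V$ with $\theta_s*V=\operatorname{div}\Phi+E$. The flow $\sum W_x\tau_x\Phi$ has norm $\lesssim wR\varepsilon$, as in (5.2). The sum $\sum W_x\tau_xE$ has norm $\lesssim R^2w\varepsilon s^{-2}$. By Cauchy–Schwarz, $\big\|\sum_I|\Phi_I|(h+1_I)\big\|\lesssim\varepsilon$. So the terms produced by (2.3) have total norm $\lesssim R^2w'\varepsilon$. ∎

### 5.2. Two microscopic flows

The estimates so far lose powers of $\log N$, which we cannot afford in the main terms. We therefore construct the main flows on much smaller scales. Set
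$$q=\lfloor(\log\ell)^4\rfloor,\qquad M=2^q,\qquad m_*=\lfloor(\log\ell)^2\rfloor.$$
Then $\ell^{Cm_*}=M^{o(1)}$. From now on $K$ denotes $(\log M)^C$, with $C$ varying from line to line. It is a power of $\log\log N$.

Fix a small $\epsilon_0>0$, and choose scales
$$r_\Delta\asymp M^{\epsilon_0^2},\qquad r_0\asymp M^{\epsilon_0},\qquad r_J\asymp r_0^{3/2},\qquad r_j=2^jr_0.$$
Write $Q_j=Q^{(r_j)}$.

Apply Proposition 4.6 and Lemma 5.3(a) *with $\ell$ replaced by $\log M$*. We obtain flows $\Phi'$ and $\Phi^J$ with range at most $Ks$, norm at most $K/s$ and supremum at most $s^C$. Here $s=r_\Delta$ for $\Phi'$ and $s=r_J$ for $\Phi^J$. The remainders, including the truncation errors, have norm at most $s^{-2}M^{-c}$. Returning to the original $\ell$, we have
$$[\Delta\hat h+\operatorname{div}\Phi']_{2r_\Delta}\lesssim M^{-c},\qquad[\hat J-Q_0+\mathbb EQ_0-\operatorname{div}\Phi^J]_{2r_J}\lesssim M^{-c}.\tag{5.3}$$
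The first observable is neutral, so its bound extends to all larger scales up to $N^2$.

For a family of observables $\Psi=(\Psi_y)$, write $\Psi\star\Phi=\sum_y\Psi_y\tau_y\Phi$. In what follows, a family paired with $\Phi'$ is always $cr_0$-slow, and a family paired with $\Phi^J$ is always $cM$-slow. Let $\Psi$ be such a family, with $\Psi_y\lesssim w_y$, and let $Y$ have range $Ks$ and supremum at most $s^C$. If $\epsilon_0$ is small enough, (4.1) and (4.7) give
$$\Big\|\sum_y\Psi_y\,\tau_y(Y-\mathbb EY)\Big\|\le M^{-c}\sum_yw_y.\tag{5.4}$$
Use Cauchy–Schwarz, and then (5.4) for $\Psi^2$ and $Y=\sum_I\Phi_I^2$. For either flow this yields
$$\|\Psi\star\Phi\|^2\le K\sum_y\mathbb E\Psi_y^2+M^{-c}\sum_yw_y^2.\tag{5.5}$$
Without any slowness assumption, we still have $\|\Psi\star\Phi\|^2\lesssim\sum w_y^2$.

Let $\kappa=\sum_I|I|\,\mathbb E\Phi'_I$. Take $\psi=\psi_0(\cdot/N)$, with $\psi_0\neq0$ Gevrey and compactly supported, and put $Y=-\hat h(\Delta\psi)$. By (5.3) and Lemma 5.4,
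$$\mathbb EY^2=\langle\psi\star\Phi',dY\rangle+o(1)=\kappa\int|\bar\partial\psi_0|^2+o(1).$$
So (G3) shows that $\kappa$ has a positive limit. We set $\Phi^\Delta=\Phi'/\kappa$.

### 5.3. Gaussian calculus

Let $\mathbf E$ denote expectation for the Gaussian field $\hat h$ with spectral density $\kappa|k|^{-2}$. Put $D_y=\partial/\partial h(y)$. The adjoint of $D$ under $\mathbf E$ is
$$\delta(\Psi)=-\kappa^{-1}\sum_y\Psi_y\,\Delta\hat h(y)-\sum_yD_y\Psi_y.$$

A *polynomial at scale $r$* is a polynomial $U$ in $\hat h$, of degree at most three, whose Fourier kernels have the form $\mathsf m(rp_1,\dots,rp_n)$. We require $\mathsf m$ to be Gevrey, compactly supported, and zero whenever some $p_i=0$.

Such a $U$ is a summable combination of products of the averaged slopes $r\,\theta_{cr}*\nabla\hat h$. So $U\lesssim1$ by Lemma 4.2, and each derivative $D_y$ gains a factor $r^{-2}$.

A *weight at scale $r$* is a family $\Psi_y=D_yU+r^{-2}\psi(y/r)$, where $\hat\psi$ is Gevrey and compactly supported.

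**Lemma 5.5.** *(a) If $\Psi$ is a weight at scale $r\in[cr_0,N^2]$, then*
$$|\operatorname{div}(\Psi\star\Phi^\Delta)-\delta(\Psi)|_r\lesssim M^{-c}.$$

*(b) Consider a product of translates of polynomials at scales in $[r_0,N]$, of total degree at most $2m_*+4$. Its expectations under $\mathbb E$ and $\mathbf E$ differ by at most $M^{-c}$.*

*Proof.* (a) Use (2.3). By (5.3) and Lemma 5.4, the sum $\sum\Psi_y\tau_y\operatorname{div}\Phi^\Delta$ can be replaced by the first term of $\delta(\Psi)$. Up to $O^*(r_\Delta r^{-3})$ in norm, the right side of (2.3) sums to
$$\sum_yD_y\Psi_y\;\tau_yY,\qquad Y=\sum_I|I|\,\Phi^\Delta_I(h+1_I).$$
Since $\mathbb EY=1$, (5.4) gives the second term of $\delta(\Psi)$.

(b) Decompose each averaged slope into dyadic frequency shells. The $n$-th shell has size $O^*(2^{-n})$, so we can stop at $n=q$. It then suffices to treat a product $Y_1\cdots Y_m$ of linear polynomials whose kernels vanish near $0$.

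Let $Y_1$ have the smallest scale $r$, and put $U=Y_2\cdots Y_m$. We have $Y_1=\delta(\psi)$, where $r^{-2}\psi$ is a deterministic weight at scale $r$. Also $\|U\|+r\|dU\|\le\ell^{Cm}$. By (a) and (5.4),
$$\mathbb E[Y_1U]=\langle\psi\star\Phi^\Delta,dU\rangle+O(M^{-c})=\sum_y\psi(y)\,\mathbb ED_yU+O(M^{-c}).$$
This is Wick's recursion. Iterating it produces only $M^{o(1)}$ terms. ∎

The kernel of $Q_j$ is $\mathsf q(p,p')\hat\theta(r_jp)\hat\theta(r_jp')$, where
$$\mathsf q(p,p')=-\operatorname{Re}\big[\gamma\,(\bar{\mathbf u}\cdot p)(\bar{\mathbf u}\cdot p')\big].$$
Let $g_j$ be the quadratic polynomial at scale $r_j$ with kernel
$$\frac{\kappa\,\mathsf q(p,p')}{|p|^2+|p'|^2}\Big[\hat\theta(r_jp)\hat\theta(r_jp')-\hat\theta(r_{j+1}p)\hat\theta(r_{j+1}p')\Big].$$
Define the stationary linear field
$$\xi_j(y)=\sum_xD_y\tau_xg_j=\sum_x\mathsf k_j(y-x)\,\hat h(x),$$
and write $\xi_j=\xi_j(0)$. Its frequencies satisfy $k_0/2\le r_j|p|\le2k_0$. The angular mean of $\mathsf q(p,-p)$ is zero. Therefore
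$$\sum_yD_y^2g_j=\mathsf k_j(0)=0,\qquad|\mathsf k_j(x)|\le C|x|r_j^{-3},\qquad\delta(Dg_j)=Q_j-Q_{j+1}.\tag{5.6}$$

The matrix $(\mathbf E\xi_i\xi_j)$ is tridiagonal with non-negative entries. By scaling, the row sum
$$\beta=\sum_i\mathbf E\,\xi_i\xi_j$$
does not depend on $j\ge1$. It is bounded above and below because $\gamma\ne0$. The operator norm of the matrix is at most $\beta$.

**Proposition 5.6 (Boltzmann–Gibbs principle).** *For $j\ge q-2$ with $r_j\le N$,*
$$\hat J=\operatorname{div}\Big(\Phi^J+\sum_{0\le i<j}Dg_i\star\Phi^\Delta\Big)+Q_j+\mathsf a_j+\mathsf b_j\cdot\nabla\hat h+Z_j.$$
*Here $r_j^2|\mathsf a_j|+r_j|\mathsf b_j|\le M^{-c}$, and $[Z_j]_R\lesssim M^{-c}$ for $r_j\le R\le N$.*

*Proof.* Let $E_{-1}$ be the second observable in (5.3). For $i\ge0$ put
$$E_i=Q_i-Q_{i+1}-\operatorname{div}(Dg_i\star\Phi^\Delta).$$
By (5.6) and Lemma 5.5(a), $[E_i]_{r_i}\lesssim M^{-c}$. Lemma 5.3(b) assigns an affine part to each $E_i$. Let $Z_j$ be $\sum_{i<j}E_i$ minus these affine parts. The identity and the bound on $Z_j$ follow, with $\mathsf a_j,\mathsf b_j$ collecting the affine parts and the constant $-\mathbb EQ_0$.

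To bound $\mathsf a_j$ and $\mathsf b_j$, continue the sum up to an index $i_*$ with $r_{i_*}\asymp N^2$. Since $[Q_{i_*}]_{r_{i_*}}\lesssim1$, Lemma 5.3(b) applies to $Q_{i_*}$ too. The difference between $\hat J$ and a divergence is neutral. So, by Lemma 5.3(c), all the affine parts add up to zero, within $e^{-\ell^2/2}$.

Thus $(\mathsf a_j,\mathsf b_j)$ is minus the sum of the affine parts of $Q_{i_*}$ and of the $E_i$ with $j\le i<i_*$. These satisfy the claimed bounds. ∎

## 6. Construction of the correctors

### 6.1. One scale

For $i\le j-3$, put $\Psi^{ji}_y=\sum_xD_xg_j\;D_y\tau_xg_i$.

**Lemma 6.1.** *Let $j\ge q$ and $r_j\le N$. There are two weights at scale $r_j$, a weight $\Psi^j$ in the second Gaussian chaos and a deterministic weight $\beta_j$ with $\sum_y\beta_j(y)=\beta$, such that $[\tilde Ag_j+\operatorname{div}\Phi_j]_{r_j}\lesssim M^{-c}$, where*
$$\Phi_j=Dg_j\star\Phi^J+\Big(\sum_{i\le j-3}\Psi^{ji}+\Psi^j-\beta_j\Big)\star\Phi^\Delta.$$

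*Proof.* By (2.2) and (5.1), $-\tilde Ag_j=\sum_xD_xg_j\,\tau_x\hat J$, up to the divergence of a flow of norm $O^*(r_j^{-3})$. Insert Proposition 5.6 with index $j-2$. Its last three terms contribute $O^*(M^{-c})$ by Lemma 5.4.

We now move the factor $D_xg_j$ inside the divergences. As in Lemma 5.5(a), formula (2.3) produces, up to admissible errors, terms $\sum_yV_y\tau_yY$. Here
$$V_y=D_y^2g_j\ \text{ for }\Phi^J,\qquad V_y=\sum_xD_yD_xg_j\;D_y\tau_xg_i\ \text{ for the }i\text{-th flow}.$$
In both cases $V_y\lesssim r_j^{-4}$. By (5.4), it suffices to check that $\sum_yV_y=0$. In the first case this is (5.6). In the second, the sum involves the kernel of $g_i$ only at $|p|,|p'|\le4k_0/r_j$, where it vanishes.

It remains to treat the cubic polynomial $\mathcal C=\sum_xD_xg_j\,\tau_xQ_{j-2}$. Its kernel vanishes near the origin. Multiplying the kernel by $\kappa/\sum|p_i|^2$ therefore gives a polynomial $U$ at scale $r_j$. The third-chaos part of $\mathcal C$ is $\delta(\Psi^j)$, where $\Psi^j$ is the derivative $D$ of the Wick ordering of $U$.

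For the first-chaos part, note that
$$\sum_{\rm cyclic}|p_3|^2\,\mathsf q(p_1,p_2)=0\qquad\text{when }p_1+p_2+p_3=0.$$
This is the identity behind the invariance of the free field for the AKPZ equation [DK]. By Wick's formula it implies, for every test function $\psi$,
$$\mathbf E\sum_x\tau_xQ_{j-2}\;D_x\big(g_j\,\hat h(\psi)\big)=0,$$
because the cutoffs in $Q_{j-2}$ equal $1$ at all the frequencies involved. Hence
$$\mathbf E[\mathcal C\,\hat h(\psi)]=-\sum_y\psi(y)\beta_j(y),\qquad\beta_j(y):=\mathbf E[g_j\,\tau_yQ_{j-2}].$$
This says that the first-chaos part of $\mathcal C$ is $-\delta(\beta_j)$. By (5.6), $\sum_y\beta_j(y)=\sum_i\mathbf E\xi_i\xi_j=\beta$.

Finally we check that $\beta_j$ is a weight. Its Fourier transform at $k$ is an integral over $p+p'=k$. After rescaling, the integrand is bounded, and it is singular only at $p=0$ or $p'=0$. These two sets do not meet on its support. Separate them by a partition of unity, and in each piece integrate over the variable that may vanish. The result is Gevrey in $k$. ∎

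### 6.2. Chains of scales

Fix $t\in[N^\epsilon,N^2]$. Let $j_*\asymp\ell$ be the largest index with $r_{j_*}\le\sqrt t/M$. A *chain* is a sequence $\mathbf j=(j_1,\dots,j_m)$ in $[q,j_*]$ with $j_{n+1}\le j_n-q$. The empty chain is allowed. We write $|\mathbf j|=m$, and $\mathbf j'$ for $\mathbf j$ without its last entry. Put
$$\xi_{\mathbf j}=\prod_n\xi_{j_n},\qquad U_{\mathbf j}=\xi_{\mathbf j'}\,(g_{j_m}-\mathbb Eg_{j_m}),\qquad\Phi_{\mathbf j}=\xi_{\mathbf j'}\,\Phi_{j_m}.$$

**Lemma 6.2.** *For $1\le|\mathbf j|\le m_*$ and $2r_{j_1}\le R\le N$,*
$$[\tilde AU_{\mathbf j}+\operatorname{div}\Phi_{\mathbf j}]_R\lesssim M^{-c}.$$

*Proof.* The observable is neutral. By Lemma 5.3 it suffices to prove the bound at $R=r_{j_1}$. Let $\varepsilon_m$ denote the bound for chains of length $m$. Lemma 6.1 gives $\varepsilon_1\le M^{-c}$. We show that
$$\varepsilon_m\le\ell^C\varepsilon_{m-1}+M^{-1/5},$$
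which is enough because $\ell^{Cm_*}=M^{o(1)}$.

Write $U_{\mathbf j}=\xi U$ and $\Phi_{\mathbf j}=\xi\Phi$, where $\xi=\xi_{j_1}$ has kernel $\mathsf k$. The objects $U$ and $\Phi$ have range $\lesssim r:=r_{j_2}\le R/M$. Up to factors $M^{o(1)}$,
$$\sum_x|d_I\tau_xU|\le1,\qquad\Big\|\sum_I|\Phi_I|(h+1_I)\Big\|\le1,\qquad|\theta_{R/4}*U|\le M^{-1}.\tag{6.1}$$
For the last bound, use (4.1) to replace $g_{j_m}-\mathbb Eg_{j_m}$ by its average on scale $cMr_{j_m}$, and apply Lemma 4.2.

By (2.2),
$$\tilde A(\xi U)+\operatorname{div}(\xi\Phi)=\xi\,(\tilde AU+\operatorname{div}\Phi)+\big(\operatorname{div}(\xi\Phi)-\xi\operatorname{div}\Phi\big)+U\tilde A\xi+\tfrac12\operatorname{div}(d\xi\,dU).$$
We average the four terms with $\theta_R$.

The first term contributes $\ell^C\varepsilon_{m-1}$, by Lemma 5.4 with $W_x=\theta_R(x)\xi(x)$ and $s=R/4$.

For the second, (5.6) gives $d_I\xi\lesssim rR^{-3}$ on the support of $\Phi$. By (2.3) and (6.1), this term contributes $M^{-1+o(1)}$.

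The third becomes $-\sum_yW_y\tau_y\hat J$, with
$$W_y=\sum_x\theta_R(x)\,\mathsf k(x-y)\,\tau_xU.$$
Take $s\asymp RM^{-1/4}$. By (6.1) and (5.6), Lemma 5.4 applies with $w=M^{-1+o(1)}R^{-2}$ and $w'=M^{o(1)}sR^{-5}$. Since $[\hat J]_s\lesssim1$, the contribution is $M^{-1/4+o(1)}$.

The fourth becomes the divergence of a flow of norm $M^{o(1)}R^{-3}$. ∎

### 6.3. Choice of the coefficients

For a family $\lambda=(\lambda_{\mathbf j})$ indexed by chains, put
$$|\lambda|^2=\sum_{\mathbf j}\beta^{|\mathbf j|}\lambda_{\mathbf j}^2,\qquad(B\lambda)_{\mathbf j}=\lambda_{\mathbf j'}-\beta\sum_i\lambda_{(\mathbf j,i)}.$$
The first term of $B\lambda$ is absent for $\mathbf j=\emptyset$. The operator $B$ is antisymmetric, with norm $O(\sqrt\ell)$.

**Lemma 6.3.** *There are families $\lambda^\pm$, supported on chains of length less than $m_*$, with $\lambda^+_\emptyset=1$, $\lambda^-_\emptyset=0$ and*
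$$|\lambda^+|^2+|B\lambda^+|^2\le C\sqrt\ell,\qquad|\lambda^-|^2+|1_\emptyset+B\lambda^-|^2\le C/\sqrt\ell.$$

*Proof.* Define
$$\nu_j=1+\beta\sum_{q\le i\le j-q}\frac1{\nu_i},\qquad\nu=\nu_{j_*+q}.$$
For $j\ge2q$ we have $\nu_j-\nu_{j-1}=\beta/\nu_{j-q}\ge\beta/\nu_{j-1}$. Hence $\nu_j^2\ge1+2\beta(j-2q)_+$. Inserting this in the definition gives $\nu_j\le C(q+\sqrt j)$. So $\nu\asymp\sqrt\ell$.

Put $u_{\mathbf j}=\prod_n(-1/\nu_{j_n})$. The recursion says exactly that $(1+B)u=\nu1_\emptyset$. By antisymmetry, $|u|^2=\nu$. Split $u=u^{\rm e}+u^{\rm o}$ according to the parity of the length. Then
$$Bu^{\rm e}=-u^{\rm o},\qquad Bu^{\rm o}=\nu1_\emptyset-u^{\rm e}.$$
For $\lambda^+=u^{\rm e}$ and $\lambda^-=-u^{\rm o}/\nu$, the two expressions in the statement equal $\nu$ and $1/\nu$.

It remains to truncate. Only the last entry of a chain can be smaller than $2q$, and $\sum_{2q\le j\le j_*}\beta\nu_j^{-2}\le C\log\ell$. So the chains of length $m$ contribute at most $Cq(C\log\ell)^{m-1}/(m-1)!$ to $|u|^2$. Discarding the lengths $m\ge m_*$ changes both expressions by less than $1/\ell$. ∎

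**Proposition 6.4.** *Let $\psi=\psi_0(\cdot/N)$, where $\hat\psi_0$ is Gevrey with compact support in $\mathbb R^2\setminus\{0\}$. There are polynomials $F_\pm$, flows $\Phi_\pm$ and observables $E_\pm$ such that*
$$\tilde AF_+=\operatorname{div}\Phi_++E_+,\qquad\delta(\psi)-\tilde AF_-=\operatorname{div}\Phi_-+E_-,$$
*and*
$$\|dF_+\|^2+\|\Phi_+\|^2+t\|E_+\|^2+t^{-1}\|F_+-h(\psi)\|^2\le KN^2\sqrt\ell,$$
$$\|dF_-\|^2+\|\Phi_-\|^2\le KN^2/\sqrt\ell,\qquad\|E_-\|+\frac{\|F_-\|}{N\sqrt t}\le M^{-c}.$$

*Proof.* Put $F_\emptyset=h(\psi)$ and $F_{\mathbf j}=\sum_x\psi(x)\tau_xU_{\mathbf j}$. For $\lambda=\lambda^\pm$, let
$$F=\sum_{\mathbf j}\lambda_{\mathbf j}F_{\mathbf j},\qquad W[\lambda]_y=\psi(y)\sum_{\mathbf j}\lambda_{\mathbf j}\,\xi_{\mathbf j}(y).$$
There are $M^{o(1)}$ chains, and the coefficients are at most $1$. We call a flow *negligible* if its norm is at most $NM^{-c}$. Since $\sum\psi=0$, (4.7) gives $\|F_{\mathbf j}\|\le M^{-1+o(1)}N\sqrt t$ for $\mathbf j\ne\emptyset$. This proves the bounds on $F_+-h(\psi)$ and $F_-$.

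**Step 1: norms of the main flows.** Under $\mathbf E$, the factors of $\xi_{\mathbf j}$ are independent. A non-zero Wick pairing between two chains must preserve their order. So the Gram matrix of the $\xi_{\mathbf j}$ is block diagonal in the length, and each block is a restriction of a tensor power of $(\mathbf E\xi_i\xi_j)$. Therefore
$$\mathbf E\Big(\sum_{\mathbf j}\lambda_{\mathbf j}\xi_{\mathbf j}\Big)^2\le|\lambda|^2.\tag{6.2}$$
By (5.5) and Lemma 5.5(b),
$$\|W[\lambda]\star\Phi^\Delta\|+\|W[\lambda]\star\Phi^J\|\le KN|\lambda|+NM^{-c}.\tag{6.3}$$
The same holds for $B\lambda$ and $1_\emptyset+B\lambda$.

Next, $D_yF=W[\lambda]_y+O(M^{-c})$. Indeed, when $D_y$ acts on $g_{j_m}$, we freeze the other factors at $y$, since they vary on a scale $M$ times larger. When it acts on another factor, we gain $M^{-1+o(1)}$, as in the last bound of (6.1).

Thus $dF$ is, up to a negligible flow, $W[\lambda]\star\Phi^0$. Here $\Phi^0_I=|I|1_I^-$ for the segments that start at $0$ and have length at most $K$. The proof of (6.3) gives $\|dF\|\le KN|\lambda|+NM^{-c}$.

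**Step 2: non-empty chains.** Apply Lemma 6.2 at a scale $R\asymp N$, and then Lemma 5.4. Up to the divergence of a negligible flow and a remainder of norm $M^{-c}$,
$$-\tilde AF_{\mathbf j}=\operatorname{div}\sum_x\psi(x)\,\xi_{\mathbf j'}(x)\,\tau_x\Phi_j,\qquad j=j_m.$$
Freeze the slow factor $\psi\xi_{\mathbf j'}$, which costs a negligible flow. Summing the weights of Lemma 6.1 over translations gives stationary fields. The weights $Dg_j$ and $\beta_j$ give $\xi_j$ and $\beta$. The weight $\Psi^j$ gives a second-chaos field $\Theta_j$, and $\Psi^{ji}$ gives
$$\Theta_{ji}(y)=\sum_x\xi_j(x)\,D_y\tau_xg_i.$$
These last two fields are centered, with bounded variance under $\mathbf E$. For $i\le j-q$ we have $\Theta_{ji}=\xi_j\xi_i+O^*(1/M)$.

The terms with $q\le i\le j-q$, together with the term $-\beta$, give the flow $W[B1_{\mathbf j}]\star\Phi^\Delta$. We bound the three other kinds of terms after summing over $\mathbf j$ with coefficients $\lambda_{\mathbf j}$.

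The terms containing $\Phi^J$ are covered by (6.3).

For each $i<q$, the field $\xi_i$ is independent of its coefficient under $\mathbf E$. By (6.2), these terms have total Gaussian norm at most $Cq|\lambda|$.

The remaining terms have the form $\sum_jV_j\Theta'_j$, where
$$\Theta_j'=\Theta_j+\sum_{j-q<i\le j-3}\Theta_{ji},\qquad V_j=\sum_{\mathbf j\text{ ending in }j}\lambda_{\mathbf j}\,\xi_{\mathbf j'}.$$
Up to an error $M^{-c}$, the field $\Theta'_j$ is centered and involves only frequencies between $cM^{-1/2}/r_j$ and $CM/r_j$. The coefficient $V_j$ involves only frequencies below $C/(Mr_j)$. So under $\mathbf E$ the two are independent, and terms whose indices differ by at least $2q$ are orthogonal. By (6.2), the sum has Gaussian second moment at most $Cq^3|\lambda|^2+M^{-c}$.

By (5.5) and Lemma 5.5(b), the three kinds of terms give a flow of norm at most $KN|\lambda|+NM^{-c}$.

**Step 3: the empty chain.** Fix $c_0$ such that $\psi$ is $c_0N$-slow. Let $r_j$ be the largest scale below $\min(M\sqrt t,c_0N)$, and insert Proposition 5.6 in (5.1).

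The flows with $q\le i\le j_*$ give $W[B1_\emptyset]\star\Phi^\Delta$, up to a negligible flow. There are $O(q)$ other flows. Each has norm at most $KN$, by (5.5) and Lemma 5.5(b).

The term $Z_j$ is handled by Lemma 5.4. The affine terms have norm $O(M^{-c}N/\sqrt t)$. Finally, $\|\sum\psi(x)\tau_xQ_j\|\le CN/\sqrt t$. This follows from (4.7) if $r_j\asymp M\sqrt t$, and from Lemma 5.5(b) if $r_j\asymp N$.

**Step 4: conclusion.** We have shown that
$$-\tilde AF=\operatorname{div}\big(W[B\lambda]\star\Phi^\Delta+\Phi\big)+E,$$
with
$$\|\Phi\|\le KN|\lambda|+NM^{-c},\qquad\|E\|\le M^{-c}+C|\lambda_\emptyset|N/\sqrt t.$$
By Lemma 5.5(a), $\delta(\psi)=\operatorname{div}(W[1_\emptyset]\star\Phi^\Delta)$, up to the divergence of a negligible flow and a remainder of norm $M^{-c}$. The proposition now follows from (6.3) and Lemma 6.3. ∎

## 7. Proof of Theorem 3.1

Let $\mathcal L=L+\mathcal T=S+\tilde A$, and let $\mathcal P_t$ be its semigroup. With $X=X_0$ we have $\mathbb E[X_t\mid h_0]=\mathcal P_tX$. Since $\mathcal T$ is bounded and antisymmetric, the inequalities of Lemma 2.1 hold for $\mathcal L$ and $\mathcal L^*$.

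By Bochner's theorem, $\langle X,\mathcal P_tX\rangle=\int\cos(\omega t)\,\mathsf m(d\omega)$ for a positive measure $\mathsf m$. Put
$$\mathcal I(t)=\big\langle X,\,X-(1-t\mathcal L)^{-1}X\big\rangle=\int\frac{\omega^2t^2}{1+\omega^2t^2}\,\mathsf m(d\omega).$$
Comparing integrands,
$$\sup_{s\le t}\mathbb E(X_s-X_0)^2\le C\,\mathcal I(t),\qquad\frac1t\int_0^t\mathbb E(X_s-X_0)^2ds\ge c\,\mathcal I(t).\tag{7.1}$$

We may assume that $\hat\varphi$ is Gevrey. Indeed, multiplying $\hat\varphi$ by a bounded function amounts to applying to $X$ a bounded function of the translations, and this commutes with $\mathcal P_t$. So the upper bounds pass to test functions with smaller $|\hat\varphi|$, and the lower bound to those with larger $|\hat\varphi|$. By Lemma 5.5(b), $\|X\|$ has a positive limit.

### 7.1. Upper bound

Apply Proposition 6.4 with $\psi_0=\varphi$, and put $F=N^{-2}F_+$. By (2.2), both $\mathcal LF$ and $\mathcal L^*F$ have the form $\operatorname{div}\Phi+E$, with $\|\Phi\|^2+t\|E\|^2\le K/T_N$.

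The function $y=F-(1-t\mathcal L)^{-1}F$ solves $y/t-\mathcal Ly=-\mathcal LF$. Pairing this equation with $y$ and using Lemma 2.1,
$$t^{-1}\|y\|^2+\|dy\|^2\le K/T_N.$$
Pairing it with $F$,
$$t^{-1}\langle F,y\rangle=\langle\mathcal L^*F,y\rangle+\tfrac12\|dF\|^2\le K/T_N.$$
The quadratic form that defines $\mathcal I$ is non-negative and bounded by $2\|\cdot\|^2$. Therefore
$$\mathcal I(t)\le2\langle F,y\rangle+4\|F-X\|^2\le Kt/T_N.$$

### 7.2. Lower bound

Choose $\psi_0$ with $-\Delta\psi_0=\kappa\varphi$, so that $\delta(\psi)=X$. Put $F=F_-$ and $E=E_-$. By Proposition 6.4 and (2.2),
$$X=-\mathcal L^*F+\operatorname{div}\Phi+E=\mathcal LF+\operatorname{div}\tilde\Phi+E,\qquad\|\Phi\|^2+\|\tilde\Phi\|^2\le KT_N.\tag{7.2}$$
Let $u=(1-t\mathcal L)^{-1}X$. By Lemma 2.1,
$$\mathcal I(t)\ge\|X-u\|^2+\tfrac t2\|du\|^2.$$
Pairing the first identity in (7.2) with $u$ gives
$$\|X\|^2-\mathcal I(t)=t^{-1}\langle F,X-u\rangle+\langle\Phi,du\rangle+\langle E,u\rangle\le\big(KT_N\,\mathcal I(t)/t\big)^{1/2}+o(1).$$
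Hence either $\mathcal I(t)\ge\|X\|^2/2$ or $\mathcal I(t)\ge ct/(KT_N)$. Together with Section 7.1 and (7.1), this proves (i).

### 7.3. Loss of memory

Use (7.2) with $t=N^2$. By density, we may take $g$ in the domain of $\mathcal L^*$, with $\|g\|=1$. Put $g_s=\mathcal P_s^*g$ and $\Gamma(s)=\langle X,g_s\rangle=\operatorname{Cov}(X_s,g(h_0))$. The second identity in (7.2) gives
$$\Gamma(s)=\frac d{ds}\langle F,g_s\rangle+\langle\tilde\Phi,dg_s\rangle+O(M^{-c}).$$
By Lemma 2.1, $\int_0^\infty\|dg_s\|^2ds\le1$.

Average this identity over $[s,s+s_0]$, where $s_0=N^2\ell^{-3}$. The first term becomes $O(\|F\|/s_0)=O(M^{-c})$. The square of the second has integral at most $KT_N$. By (7.1) and the upper bound, the averaging changes $\Gamma(s)$ by at most $(K\ell^{-5/2})^{1/2}$. Consequently
$$\int_0^{N^2\ell}\Gamma(s)^2ds\le KT_N+CN^2\ell\,\big(M^{-c}+K\ell^{-5/2}\big),$$
which is at most $KT_N$ after enlarging $K$. This proves (ii). ∎

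## References

[ABK] S. Armstrong, A. Bou-Rabee, T. Kuusi, *Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift*, arXiv:2404.01115.

[BCT] A. Borodin, I. Corwin, F. L. Toninelli, *Stochastic heat equation limit of a (2+1)d growth model*, arXiv:1601.02767.

[BF] A. Borodin, P. L. Ferrari, *Anisotropic growth of random surfaces in 2+1 dimensions*, Comm. Math. Phys. 325 (2014), 603–684.

[Bo] C. Boutillier, *Pattern densities in fluid dimer models*, arXiv:math/0603324.

[CET] G. Cannizzaro, D. Erhard, F. L. Toninelli, *The stationary AKPZ equation: logarithmic superdiffusivity*, Comm. Pure Appl. Math. 76 (2023), 3044–3103.

[CF] S. Chhita, P. L. Ferrari, *A combinatorial identity for the speed of growth in an anisotropic KPZ model*, arXiv:1508.01665.

[CFT] S. Chhita, P. L. Ferrari, F. L. Toninelli, *Speed and fluctuations for some driven dimer models*, arXiv:1705.07641.

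[CMOW] G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang, *The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off*, Ann. Probab. (2025).

[CMT] G. Cannizzaro, Q. Moulard, F. L. Toninelli, *Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension*, arXiv:2501.00344.

[DK] R. A. da Silveira, M. Kardar, *Nonlinear stochastic equations with calculable steady states*, Phys. Rev. E 68 (2003).

[GJ] P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).

[Ke] R. Kenyon, *Lectures on dimers*, arXiv:0910.3129.

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[LeT] V. Lerouvillois, F. L. Toninelli, *Hydrodynamic limit for a 2D interlaced particle process*, arXiv:2003.08161.

[LQSY] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, *Superdiffusivity of asymmetric exclusion process in dimensions one and two*, Comm. Math. Phys. 244 (2004).

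[LRS] M. Luby, D. Randall, A. Sinclair, *Markov chain algorithms for planar lattice structures*, SIAM J. Comput. 31 (2001).

[LT] M. Legras, F. L. Toninelli, *Hydrodynamic limit and viscosity solutions for a 2D growth process in the anisotropic KPZ class*, arXiv:1704.06581.

[M] Q. Moulard, *Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process*, arXiv:2610.18847.

[T] F. L. Toninelli, *A (2+1)-dimensional growth process with explicit stationary measures*, Ann. Probab. 45 (2017).

[Wi] D. B. Wilson, *Mixing times of lozenge tiling and card shuffling Markov chains*, Ann. Appl. Probab. 14 (2004).

[Wo] D. E. Wolf, *Kinetic roughening of vicinal surfaces*, Phys. Rev. Lett. 67 (1991).

[Y] H.-T. Yau, *$(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process*, Ann. of Math. 159 (2004).
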